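\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}

\title{Few sums force almost maximal $k$-fold product sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $k\ge2$ and $\eps>0$ there is $c>0$ such that every large finite $A\subset\C$ with $|A+A|\le|A|^{1+c}$ has at least $|A|^{k-\eps}$ products of $k$ elements. In particular $|AAA|\ge|A|^{3-\eps}$. This follows from a divisor bound of optimal shape for sets with small doubling. For sets of rationals, the loss is polynomial in the doubling constant and $\log|A|$.
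\end{abstract}
\maketitle

\section*{Notation}

We write $U\ll V$, $V\gg U$ or $U=O(V)$ if $U\le CV$ for an absolute constant $C$. A subscript records what else $C$ may depend on. Logarithms are natural, and $\log^+=\max\{0,\log\}$.

The sumset of $A$ is $A+A$, its $k$-fold product set is $A^{(k)}$, and $m\cdot A=\{ma:a\in A\}$. The number of solutions of $a_1\cdots a_k=\lambda$ with $a_i\in A_i$ is $r_{A_1\cdots A_k}(\lambda)$.

Apart from one random shift of a grid, all random variables take finitely many values. We use $H$ for Shannon entropy, $I$ for mutual information, and $h(\theta)=-\theta\log\theta-(1-\theta)\log(1-\theta)$. The variable $X$ conditioned on an event $E$ is written $X|E$.

\section{Introduction}

A finite set $A\subset\R$ with few sums has many products. For two factors this was made precise by Elekes and Ruzsa \cite{ER}, and Solymosi \cite{So} proved that $|A+A|\le K|A|$ implies $|AA|\gg|A|^2/(K^2\log|A|)$. Roche-Newton and Shkredov \cite{RNS} were the first to pass the exponent $2$ by using more factors. They showed that
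\[
|AAA|\ge|A|^{2+\frac1{392}-o(1)}K^{-\frac{125}{56}},
\]
and conjectured that $A^{(k)}$ has essentially the maximal size $|A|^k$ as soon as $K\le|A|^c$ for a small $c>0$.

For bounded $K$, Chang \cite{Ch} had obtained $|A^{(k)}|\ge|A|^{k-o(1)}$ from Freiman's theorem and a divisor bound in generalised progressions. When $K$ is a small power of $|A|$, the closest work we know is that of Hanson, Roche-Newton and Rudnev \cite{HRR}. They proved for positive reals that
\[
\big|A^{(2^{k-1})}/A^{(2^{k-1}-1)}\big|\ge|A|^{k-o(1)}K^{-O_k(1)}.
\]
See \cite{BHR,Mu} for related energy estimates. This needs exponentially many variables to reach the exponent $k$. Together with the Pl\"unnecke--Ruzsa inequality it gives the exponent $15/7$ for $AAA$. We obtain the optimal exponent for every number of factors.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $0<\eps\le1$ there is $c\ge\exp(-O_k(1/\eps))$ such that every sufficiently large finite set $A\subset\C$ with $|A+A|\le|A|^{1+c}$ satisfies
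\[
|A^{(k)}|\ge|A|^{k-\eps}.
\]
\end{theorem}

The conjecture in \cite{RNS} was stated with a logarithmic loss in place of $|A|^\eps$, and in that form it is false. Bloom, Sawin, Schildkraut and Zhelezov \cite[Corollary 1.3]{BSSZ} found, for each $c\in(0,1)$, arbitrarily large $A\subset\R$ with $|A+A|\le|A|^{1+c}$ and $|AA|\le|A|^{2-c_0c}$, where $c_0>0$ is absolute. Since $|A^{(k)}|\le|AA||A|^{k-2}$, the $\eps$ in Theorem \ref{thm:main} cannot be removed, and necessarily $c\ll\eps$.

Theorem \ref{thm:main} comes from a pointwise estimate.

\begin{theorem}\label{thm:divisor}
For every $k\ge2$ there is $C_k>0$ with the following property. Let $K\ge2$, and let $A_1,\dots,A_k\subset\C$ satisfy $1\le|A_i|\le N$ and $|A_i+A_i|\le K|A_i|$. Then for all $\lambda\ne0$ and $0<\eps\le1$,
\[
r_{A_1\cdots A_k}(\lambda)\le K^{\exp(C_k/\eps)}N^{\eps}.
\]
\end{theorem}

For $K=2$ and $\eps$ of order $1/\log\log N$, this recovers the classical divisor bound $\exp(O_k(\log N/\log\log N))$. That order is attained when $A_i=\{1,\dots,N\}$, so Theorem \ref{thm:divisor} is sharp apart from the value of $C_k$.

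The theorem also bounds the $k$-fold multiplicative energy of $A\setminus\{0\}$ by $K^{\exp(C_k/\eps)}|A|^{k+\eps}$. Applied to a translate of $P\subset\C$ and its complex conjugate, it shows that a planar set $P$ with doubling at most $K$ has at most $K^{\exp(C_2/\eps)}|P|^\eps$ points on any circle.

Since Theorem \ref{thm:main} concerns only a typical product, one may hope that it holds with a loss as small as in Solymosi's bound. For rational sets we prove this, up to the value of the exponents.

\begin{theorem}\label{thm:rational}
There is an absolute constant $C$ with the following property. Let $A\subset\Q$ be finite, with $|A|\ge3$ and $|A+A|\le K|A|$, where $K\ge2$. Then there is $A'\subset A$ with $|A'|\ge|A|/2$ such that, for all $k\ge2$, no number has more than $(K\log|A|)^{Ck^2}$ representations as a product of $k$ elements of $A'$. In particular,
\[
|A^{(k)}|\ge\frac{|A|^k}{2^k(K\log|A|)^{Ck^2}}.
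\]
\end{theorem}

We have not been able to extend Theorem \ref{thm:rational} to real sets. It remains open whether Theorem \ref{thm:main} holds with $c\gg_k\eps$.

Both proofs study a random solution $(X_1,\dots,X_k)$ of $x_1\cdots x_k=\lambda$. If $Y$ is uniform on $A_i$, then $X_i+Y$ reveals at most $\log K$ of information about $X_i$. Suppose that, for some absolute value, $X_i$ is sometimes far larger than usual. Then either $X_i+Y$ reveals when this happens, or $Y$ carries a lot of entropy at that scale. Either way we can afford to condition on the event. As the product is fixed, an unusually small factor forces an unusually large one. So repeated conditioning leaves a family of solutions whose ratios have bounded height on average. Finally, a set with small doubling has few elements of bounded height.

Several ingredients have precedents. Decomposition by valuations was used for the opposite problem (few products, many sums) by Bourgain and Chang \cite{BC}, and in the form of decision trees by P\'alv\"olgyi and Zhelezov \cite{PZ}. For entropy versions see Green, Manners and Tao \cite{GMT} and Zhang, Zeng and Wang \cite{ZZW}. Reduction modulo $2$, as in Lemma \ref{lem:mod2}, and the fibring argument in Lemma \ref{lem:typical} follow \cite{GMT}. The sampling in Lemma \ref{lem:height} is modelled on Dudley's packing argument \cite{Du}. The plan of treating all places of a number field together, with random grids at the infinite ones, is borrowed from the weak pinned distance theorem \cite{OAI}, although no result of that paper is used.

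\subsection{Other tools}

We need one case of Pl\"unnecke's inequality (see \cite{Pe}): if $|A+A|\le K|A|$, then $|A+A+A+A|\le K^4|A|$.

We use the chain rule, data processing, and the inequalities of Fano and Pinsker, for which see \cite{CT}. Let $E$ be an event of probability $\theta\in(0,1)$, and let $Y$ be independent of $(X,1_E)$. Then
\begin{equation}\label{mix}
H(X+Y)=I(1_E;X+Y)+\theta H(X+Y|E)+(1-\theta)H(X+Y|E^c).
\end{equation}
Let $G$ be another event of positive probability, and put $a=\Prob(G|E^c)$ and $b=\Prob(G|E)$. Writing $I(1_E;1_G)$ as an average of two relative entropies gives
\begin{align}
I(1_E;1_G)&\ge2\theta(1-\theta)(b-a)^2,\label{pinsker}\\
I(1_E;1_G)&\ge\theta\Big(b\log\frac1{\Prob(G)}-\log2\Big).\label{rare}
\end{align}
The first bound is Pinsker's inequality. For the second, keep only the term belonging to $E$.

Let $F$ be a number field of degree $d$. For $p$ a prime or $p=\infty$, let $\Sigma_p$ be the set of the $d$ embeddings of $F$ into $\overline{\Q}_p$, or into $\C$ if $p=\infty$. Put $|x|_\sigma=|\sigma x|_p$ for $\sigma\in\Sigma_p$. The Weil height
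\[
\hgt(x)=\frac1d\sum_p\sum_{\sigma\in\Sigma_p}\log^+|x|_\sigma
\]
satisfies $\hgt(1/x)=\hgt(x)$ and $\hgt(x-y)\le\hgt(x)+\hgt(y)+\log2$. See \cite[Chapter 1]{BG}.

The last tool is needed only for Theorem \ref{thm:rational}. For $U,U'$ with values in an abelian group, put
\[
\Delta(U,U')=H(U+U')-\tfrac12H(U)-\tfrac12H(U'),
\]
where the sum is of independent copies. By \cite[Proposition 1.3]{GMT}, there is an absolute $\eps_0>0$ such that, if $\Delta(U,U')\le\eps_0$, then $\Delta(U,W)\le12\Delta(U,U')$ for some $W$ uniform on a finite subgroup. The group $\Z/p\Z$ has just two subgroups, so in this group we always have
\begin{equation}\label{gmt}
\min\{1,\ H(U),\ \log p-H(U)\}\ll\Delta(U,U').
\end{equation}

\section{The proof for complex numbers}

Until the proof of Theorem \ref{thm:divisor} we work in a number field $F$. No constant depends on $F$. We begin by counting elements of small height.

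\begin{lemma}\label{lem:mod2}
Let $A\subset F$ be finite with $|A+A|\le K|A|$, and let $\Gamma$ be an additive subgroup of $F$. The intersection of $A$ with any coset of $\Gamma$ meets at most $K^4$ cosets of $2\cdot\Gamma$.
\end{lemma}

\begin{proof}
Let $R\subset A$ lie in one coset of $\Gamma$, with its elements distinct modulo $2\cdot\Gamma$. Let $P\subset A$ contain one element from each coset of $\Gamma$ that meets $A$. Let $B$ be a largest intersection of $A$ with a coset of $\Gamma$, so that $|P||B|\ge|A|$.

The sums $x+y+2z$ with $(x,y,z)\in P\times R\times B$ are distinct. Indeed, the sum modulo $\Gamma$ determines $x$, then the sum modulo $2\cdot\Gamma$ determines $y$, and then $z$ is determined. Hence $|R||A|\le|A+A+A+A|\le K^4|A|$.
\end{proof}

\begin{lemma}\label{lem:height}
Let $A\subset F$ be finite with $|A+A|\le K|A|$, where $K\ge2$. For $B\ge1$, at most $K^{O(B)}$ elements of $A$ have height at most $B$.
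\end{lemma}

\begin{proof}
Let $D$ be the set of these elements, and assume that $n=|D|\ge2$. Put $T=\lceil2^{15}B\rceil$, and take $\sigma\in\Sigma_2$ uniformly at random. For distinct $x,y\in D$, both $x$ and $1/(x-y)$ have height at most $3B$. By Markov's inequality, each of the events
\begin{equation}\label{bad}
|x|_\sigma>2^T,\qquad|x-y|_\sigma\le2^{-T}
\end{equation}
has probability at most $3B/(T\log2)\le2^{-12}$.

Choose $\sigma_1,\dots,\sigma_m$ independently, where $m=\lceil\frac12\log_2n\rceil$. A given event in \eqref{bad} holds for at least $m/2$ of them with probability at most $2^m2^{-6m}$. There are at most $n^2\le2^{4m}$ events. We may therefore fix the $\sigma_j$ so that each event holds for fewer than $m/2$ indices $j$.

For $S\subset\{1,\dots,m\}$ with $|S|>m/2$, consider the additive group
\[
\Gamma_S=\{z\in F:|z|_{\sigma_j}\le2^T\text{ for all }j\in S\}.
\]
These groups cover $D$. If $x,y\in D$ and $x-y\in2^{2T}\cdot\Gamma_S$, then $|x-y|_{\sigma_j}\le2^{-T}$ for all $j\in S$, so $x=y$. Applying Lemma \ref{lem:mod2} $2T$ times gives $|D\cap\Gamma_S|\le K^{8T}$. Thus $n\le2^mK^{8T}\le2\sqrt n\,K^{8T}$, and the lemma follows.
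\end{proof}

We next introduce the quantity that pays for conditioning. Fix $k\ge2$ and an integer $L$ that is sufficiently large in terms of $k$. Put
\[
\alpha=\frac{2k}{\log L},\qquad\beta=L^9.
\]
For independent $F$-valued random variables $X$ and $Y$, define
\[
\Phi_Y(X)=\alpha H(Y)+\beta\big(H(X+Y)-H(Y)\big),\qquad\Phi(X)=\inf_Y\Phi_Y(X)\ge0.
\]
By \eqref{mix}, every event $E$ of probability $\theta\in(0,1)$ satisfies
\begin{equation}\label{concave}
\Phi(X)\ge\theta\Phi(X|E)+(1-\theta)\Phi(X|E^c).
\end{equation}
Say that $X$ \emph{splits} if some such event, determined by $X$, satisfies the stronger inequality
\begin{equation}\label{split}
\Phi(X)\ge h(\theta)+\theta\Phi(X|E)+(1-\theta)\Phi(X|E^c).
\end{equation}

Call an absolute value $|\cdot|$ on $F$ \emph{admissible} if it is ultrametric or comes from an embedding into $\C$, and if $|j|\ge1/L$ for all integers $1\le j\le L$. The next lemma is the heart of the proof.

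\begin{lemma}\label{lem:tail}
Suppose that $X$ does not split. Let $|\cdot|$ be admissible, and let $\rho>0$ satisfy $\Prob(|X|\le\rho)\ge1/k$. Then
\[
\E\log^+(|X|/\rho)\le24\log L.
\]
\end{lemma}

\begin{proof}
Put $M=L^{12}$ and $\theta_i=\Prob(|X|>M^i\rho)$ for $i\ge0$. If $\theta_i\le2^{-i}$ for all $i$, then $\E\log^+(|X|/\rho)\le\sum_i\theta_i\log M\le24\log L$. We assume otherwise and show that $X$ splits.

\emph{Step 1: the event.} The maximum of $2^i\theta_i$ exceeds $1$, so it is attained at some $i=j+1\ge1$. Set
\[
t=M^j\rho,\qquad E=\{|X|>t\},\qquad\theta=\theta_j,
\]
and write $X^+=X|E$ and $X^-=X|E^c$. Then $0<\theta\le1-1/k$. Maximality gives $\theta_{j+1}\ge\theta/2$, that is,
\begin{equation}\label{far}
\Prob(|X^+|>Mt)\ge\tfrac12.
\end{equation}
It also gives $1\le2^{j+1}\theta$ and $\theta_i\le2^{j+1-i}\theta$. Therefore
\begin{equation}\label{near}
\E|X^-|\le k\rho\Big(1+\sum_{i=0}^{j-1}M^{i+1}\theta_i\Big)\le4k\theta\rho\sum_{l=0}^jM^l2^{j-l}\le8k\theta t.
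\end{equation}

\emph{Step 2: a partition at an intermediate scale.} Let $s=Mt/(4L)$. We define a partition of $F$ into cells, depending on a random parameter $\omega$ that is independent of everything else. In the ultrametric case the cells are the cosets of $\{z:|z|\le s\}$, and $\omega$ is constant. In the complex case they are cut out by a grid of half-open squares of side $s$, translated by a uniform $\omega\in[0,s)^2$.

Let $\pi(z)$ be the cell containing $z$. In both cases $\Prob(\pi(z)=\pi(w))=\phi(z-w)$ for a function $\phi$ with
\[
\phi(z)\ge1-2|z|/s\ \text{ for all }z,\qquad\phi(z)=0\ \text{ for }|z|>2s.
\]
Fix any $Y$ independent of $X$. By \eqref{near},
\begin{equation}\label{cross}
\Prob\big(\pi(X^-+Y)\ne\pi(Y)\big)\le64k\theta L^{-11}\le q,\qquad\text{where }q=\theta L^{-10}.
\end{equation}

Put $\eta=H(\pi(Y)|\omega)$. In the infimum defining $\Phi(X^-)$ we may use $Y$ conditioned on any cell. Averaging over the cell and over $\omega$, and applying the chain rule, we get
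\[
\Phi(X^-)\le\Phi_Y(X^-)-\alpha\eta+\beta H\big(\pi(Y)\,|\,X^-+Y,\omega\big).
\]
As $|X^-|\le s$, there are at most nine possibilities for $\pi(Y)$ given $X^-+Y$ and $\omega$. By \eqref{cross} and Fano's inequality, the last term is at most
\[
\beta q\log\frac{8e}q=\frac\theta L\log\frac{8eL^{10}}\theta\le h(\theta).
\]
Here we used that $L$ is large, that $h(\theta)\ge\theta\log(1/\theta)$, and that $h(\theta)\ge\theta(1-\theta)\ge\theta/k$.

Write $J=I(1_E;X+Y)$. From \eqref{mix} and $(1-\theta)\alpha\ge2/\log L$ we now have
\[
\Phi_Y(X)\ge\theta\Phi(X^+)+(1-\theta)\Phi(X^-)+\beta J+\frac{2\eta}{\log L}-h(\theta).
\]
Since $Y$ is arbitrary, \eqref{split} will follow once we show that $\beta J+2\eta/\log L\ge2h(\theta)$. We may thus assume that
\begin{equation}\label{eta}
\eta<h(\theta)\log L,
\end{equation}
and it remains to prove that $\beta J\ge2h(\theta)$.

\emph{Step 3: a long translation moves $Y$.} Let $Y'$ be an independent copy of $Y$, and put
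\[
\psi(x)=\Prob\big(\pi(x+Y)=\pi(Y')\big)=\E\phi(x+Y-Y').
\]
Jensen's inequality and \eqref{eta} give $\psi(0)\ge e^{-\eta}\ge L^{-\log2}\ge2/L$.

For a cell $Q$, let $u_x(\omega,Q)=\Prob(x+Y\in Q)$. With respect to the inner product $\E_\omega\sum_Q$, we have $\langle u_x,u_y\rangle=\psi(x-y)$. Hence $\|u_x-u_y\|^2=2(\psi(0)-\psi(x-y))$. It follows that $\psi(x)\le\psi(0)$ for all $x$, and, by the triangle inequality, that
\[
\psi(0)-\psi(lx)\le l^2(\psi(0)-\psi(x))\qquad(l=1,2,\dots).
\]

Now let $|x|>Mt=4Ls$. By admissibility, the points $0,x,\dots,Lx$ are more than $4s$ apart. So for any $w$, at most one of the numbers $\phi(w+lx)$, $0\le l\le L$, is nonzero. Thus $\sum_{l=0}^L\psi(lx)\le1$. In particular $\psi(lx)\le1/L\le\psi(0)-1/L$ for some $1\le l\le L$. We conclude that
\begin{equation}\label{moved}
\psi(x)\le\psi(0)-L^{-3}\quad\text{and}\quad\psi(x)\le1-\psi(0)\qquad\text{for }|x|>Mt.
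\end{equation}

\emph{Step 4: detecting $E$.} Let $G$ be the event $\pi(X+Y)\ne\pi(Y')$. It is determined by $X+Y$ and the independent pair $(Y',\omega)$, so $J\ge I(1_E;1_G)$. Put $a=\Prob(G|E^c)$ and $b=\Prob(G|E)=1-\E\psi(X^+)$. By \eqref{cross}, \eqref{far} and \eqref{moved},
\[
a\le1-\psi(0)+q,\qquad b\ge1-\psi(0)+\tfrac12L^{-3},\qquad b\ge\tfrac12\psi(0).
\]

If $\theta\ge1/L$, we use $b-a\ge\frac14L^{-3}$. Then \eqref{pinsker} gives $J\ge1/(8kL^7)$, so $\beta J\ge2\ge2h(\theta)$.

If $\theta<1/L$, then $h(\theta)\le2\theta\log(1/\theta)$, and \eqref{eta} gives
\[
1-\psi(0)\le\eta\le2\theta\log^2(1/\theta).
\]
As $L$ is large, it follows that $b\ge1/4$ and $\Prob(G)\le\theta+a\le\sqrt\theta$. By \eqref{rare},
\[
J\ge\theta\Big(\frac18\log\frac1\theta-\log2\Big)\ge\frac{h(\theta)}{32},
\]
and again $\beta J\ge2h(\theta)$.
\end{proof}

The equation $x_1\cdots x_k=\lambda$ enters only now.

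\begin{lemma}\label{lem:entropy}
Let $A_1,\dots,A_k\subset F$ be finite with $|A_i+A_i|\le K|A_i|$, where $K\ge2$, and let $\lambda\in F\setminus\{0\}$. If $X=(X_1,\dots,X_k)$ takes values in $A_1\times\dots\times A_k$ and always satisfies $X_1\cdots X_k=\lambda$, then
\[
H(X)\le\sum_{i=1}^k\Phi(X_i)+L^2\log K.
\]
\end{lemma}

\begin{proof}
We induct on the size of the support of $X$. Suppose first that some $X_i$ splits, by means of an event $E$. Then
\[
H(X)=h(\theta)+\theta H(X|E)+(1-\theta)H(X|E^c).
\]
Both $X|E$ and $X|E^c$ have smaller support than $X$. The claim follows from the inductive hypothesis, using \eqref{split} for $X_i$ and \eqref{concave} for the other coordinates.

Suppose now that no $X_i$ splits, which includes the base case. Let $|\cdot|$ be admissible, and let $\rho_i>0$ be minimal with $\Prob(|X_i|\le\rho_i)\ge1/k$. Then $\Prob(|X_i|<\rho_i)<1/k$, so with positive probability $|X_i|\ge\rho_i$ for all $i$. Hence $\rho_1\cdots\rho_k\le|\lambda|$, which means that $\sum_i\log(|X_i|/\rho_i)\ge0$ always. By Lemma \ref{lem:tail},
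\[
\sum_i\E\big|\log(|X_i|/\rho_i)\big|\le2\sum_i\E\log^+(|X_i|/\rho_i)\le48k\log L.
\]
If $X_i'$ is an independent copy of $X_i$, it follows that
\begin{equation}\label{local}
\E\big|\log|X_i/X_i'|\big|\le96k\log L.
\end{equation}

Let $\sigma\in\Sigma_p$. If $p\le L$ or $p=\infty$, then $|\cdot|_\sigma$ is admissible. If $p$ is a prime larger than $L$, then $|\cdot|_\sigma^T$ is admissible for every $T>0$, and letting $T\to\infty$ in \eqref{local} shows that $|X_i/X_i'|_\sigma=1$ always. Summing over all $p$ and $\sigma$ gives
\[
\E\hgt(X_i/X_i')\le96kL\log L.
\]

Choose a value $x$ of $X_i'$ for which $\E\hgt(X_i/x)$ obeys the same bound, and put $B=1+\lfloor\hgt(X_i/x)\rfloor$. Comparison with the distribution $(2^{-n})_{n\ge1}$ gives $H(B)\le(\log2)\,\E B$. Lemma \ref{lem:height}, applied to $x^{-1}\cdot A_i$, gives $H(X_i|B)\ll(\log K)\,\E B$. Therefore
\[
H(X)\le\sum_iH(X_i)\ll k^2L\log L\log K.
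\]
As $L$ is large, $H(X)\le L^2\log K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisor}]
Consider the $\Q$-algebra generated by the elements of the $A_i$, by $\lambda^{\pm1}$, and by the inverses of all nonzero differences within each $A_i$. By the Nullstellensatz, its quotient by a maximal ideal is a number field $F$. The quotient map is injective on each $A_i$, does not enlarge sumsets, and does not send $\lambda$ to zero. We may therefore assume that the $A_i$ and $\lambda$ lie in $F$. We may also assume that there is at least one solution.

Let $X$ be uniform on the set of solutions. Taking $Y$ uniform on $A_i$ shows that $\Phi(X_i)\le\alpha\log N+\beta\log K$. Lemma \ref{lem:entropy} then gives
\[
\log r_{A_1\cdots A_k}(\lambda)\le\frac{2k^2}{\log L}\log N+(kL^9+L^2)\log K
\]
for every integer $L\ge L_0(k)$. Take $L=\max\{L_0(k),\lceil e^{2k^2/\eps}\rceil\}$.
\end{proof}

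\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N=|A|$ and $c=\frac\eps3\exp(-3C_k/\eps)$. Apply Theorem \ref{thm:divisor} with $K=N^c$ and with $\eps/3$ in place of $\eps$. Each nonzero number is then a product of $k$ elements of $A$ in at most $N^{2\eps/3}$ ways. Hence $|A^{(k)}|\ge(N-1)^kN^{-2\eps/3}\ge N^{k-\eps}$ for large $N$.
\end{proof}

\section{The proof for rational numbers}

Over $\Q$ the valuations determine a number up to sign, so neither grids nor heights are needed. This allows us to keep track of the cost of each prime.

After a dilation we may assume that $A\subset\Z$. Let $N=|A|$, and let $Y$ be uniform on $A$. For an integer $m\ge1$ and a prime $p$, put
\[
H_m=H(Y\bmod m),\qquad\delta(m,p)=H_{mp}-H_m\in[0,\log p].
\]
Since conditioning does not increase entropy,
\begin{equation}\label{monotone}
\delta(m',p)\le\delta(m,p)\qquad\text{if }m\mid m'\text{ and }p\nmid m'/m.
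\end{equation}

For an integer $x\ne0$, write $|x|=p_1\cdots p_n$ with primes $p_1\le\dots\le p_n$. Call the divisors $m_j=p_1\cdots p_j$, $0\le j\le n$, the \emph{chain} of $x$, and define
\[
\ell(x)=\sum_{j=1}^n\min\{1,\delta(m_{j-1},p_j)\}.
\]
This is a substitute for the number of prime factors of $x$. We first show that it controls the number of representations, and then that it is usually small.

\begin{lemma}\label{lem:tree}
Let $A'\subset A\setminus\{0\}$, and suppose that $\ell(x)\le B$ for all $x\in A'$. Then no number has more than $(2K)^ke^{k^2B}$ representations as a product of $k$ elements of $A'$.
\end{lemma}

\begin{proof}
Let $X=(X_1,\dots,X_k)$ be uniform on the representations of $\lambda$, and independent of $Y$. We build a binary tree whose nodes are sets of representations, with the full set as root. In describing a node, we condition $X$ on it.

A node is a leaf if all the valuations $v_p(X_i)$ are constant on it. A leaf has at most $2^k$ elements. At any other node, let $p$ be the least prime for which some $v_p(X_i)$ is not constant. Let $t_i$ be maximal with $\Prob(v_p(X_i)\ge t_i)\ge1/k$. With positive probability $v_p(X_i)\le t_i$ for all $i$, so $\sum_it_i\ge v_p(\lambda)$. If $v_p(X_i)\ge t_i$ held surely for all $i$, then every $v_p(X_i)$ would be constant. So we can choose $i$ such that
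\[
E=\{v_p(X_i)<t_i\}\quad\text{has probability}\quad\theta\in(0,1-1/k].
\]
The children of the node are $E$ and $E^c$.

Let $w$ be the part of $X_i$ composed of primes less than $p$, which is constant on the node. Let $u$ be the least value of $v_p(X_i)$ on the node, and put $m=wp^u$ and $m'=wp^{t_i}$. Then $m$ always divides $X_i$, and $m'$ divides $X_i$ exactly when $E$ fails. Thus $X_i+Y$ determines $Y\bmod m$, while $X_i+Y$ and $Y\bmod m'$ together determine $1_E$. It follows that $H(1_E|X_i+Y)\le H_{m'}-H_m$, and so
\begin{equation}\label{node}
h(\theta)\le I(1_E;X_i+Y)+k(1-\theta)\min\{1,H_{m'}-H_m\}.
\end{equation}

Sum \eqref{node} over the internal nodes, each weighted by its probability. The left side gives the entropy of the leaf containing $X$, which is at least $H(X)-k\log2$. By the chain rule, the first term on the right contributes at most
\[
\sum_iI(X;X_i+Y)=\sum_i\big(H(X_i+Y)-H(Y)\big)\le k\log K.
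\]

The second term contributes $k$ times the expected sum of $\min\{1,H_{m'}-H_m\}$ over those nodes on the path of $X$ at which $E$ fails. Among these nodes, consider the ones using a given index $i$. Their pairs $(m,m')$ are the endpoints of non-overlapping segments of the chain of $X_i$. As $\min\{1,\cdot\}$ is subadditive, their total is at most $\ell(X_i)\le B$. Hence $H(X)\le k\log(2K)+k^2B$.
\end{proof}

\begin{lemma}\label{lem:typical}
At least $N/2$ nonzero elements $x\in A$ satisfy
\[
\ell(x)\ll\log K+\log\log N.
\]
\end{lemma}

\begin{proof}
For $x\ne0$, write $\delta_j=\delta(m_{j-1},p_j)$. Call $j$ \emph{full} if $\delta_j\ge\log p_j-\frac1{10}$.

We first show that, for every $x$, the indices that are not full contribute $O(\log K)$ to $\ell(x)$. Fix $j$, and write $m=m_{j-1}$ and $p=p_j$. For $0\le c<m$, let $U_c$ be the variable $(Y-c)/m\bmod p$ conditioned on $Y\equiv c\pmod m$. Let $Y'$ be an independent copy of $Y$, and let $c$ and $c'$ be the residues of $Y$ and $Y'$ modulo $m$. Then $\delta_j=\E_cH(U_c)$. Put $\Delta_j=\E_{c,c'}\Delta(U_c,U_{c'})$ and $S=Y+Y'$. We have
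\[
H(S\bmod m_j\,|\,S\bmod m_{j-1})\ge H(S\bmod m_j\,|\,c,c')=\Delta_j+\delta_j.
\]
Also $H(S\,|\,S\bmod m_n)\ge H(Y\,|\,Y\bmod m_n)=H(Y)-\sum_j\delta_j$. Adding these inequalities gives
\[
\sum_j\Delta_j\le H(S)-H(Y)\le\log K.
\]

A sum of independent variables has at least the entropy of each summand. Hence $|H(U_c)-H(U_{c'})|\le2\Delta(U_c,U_{c'})$, and so $\E_c|H(U_c)-\delta_j|\le2\Delta_j$. The function $f(y)=\min\{1,y,\log p-y\}$ is $1$-Lipschitz, so \eqref{gmt} yields
\[
f(\delta_j)\le\E_cf(H(U_c))+2\Delta_j\ll\Delta_j.
\]
If $j$ is not full, then $\min\{1,\delta_j\}\le10f(\delta_j)$. Summing over $j$ proves the claim.

To count the full indices, we attach two integers $w(x)$ and $q(x)$ to $x$. Start with $w=q=1$, and run through the primes in increasing order. At the prime $p$, let $a_1<\dots<a_b$ be the integers $0\le a<v_p(x)$ satisfying
\begin{equation}\label{greedy}
\delta(wp^a,p)\ge\log p-\tfrac1{10}.
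\end{equation}
If $b\ge1$, replace $q$ by $qp^b$ and $w$ by $wp^{a_b+1}$. Write $\Omega(q)$ for the number of prime factors of $q$, counted with multiplicity. The final values have the following properties.
\begin{itemize}
\item[(i)] We have $w\mid x$, and by \eqref{monotone} there are at most $\Omega(q)$ full indices.
\item[(ii)] We have $H_w\ge\log q-\Omega(q)/10$. Since $\delta\le\log N$, every prime factor of $q$ is at most $2N$.
\item[(iii)] The integer $q$ determines $w$. Indeed, at each prime, $a_b$ is the $b$-th smallest non-negative solution of \eqref{greedy}, and that condition involves only $p$ and the current value of $w$.
\end{itemize}

The set $A$ meets at least $\exp(H_w)$ classes modulo $w$, so
\[
\exp(H_w)\,|A\cap w\Z|\le|A+A|\le KN.
\]
By (i)--(iii), a given $q$ therefore arises from at most $KNe^{\Omega(q)/10}/q$ elements of $A$. As $\frac32e^{1/10}\le\frac53$, Mertens' theorem gives
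\[
\sum_{x\in A\setminus\{0\}}\Big(\frac32\Big)^{\Omega(q(x))}\le KN\prod_{p\le2N}\Big(1-\frac5{3p}\Big)^{-1}\ll KN(\log N)^{5/3}.
\]
So $\Omega(q(x))\ll\log K+\log\log N$ for all but at most $N/6$ nonzero $x\in A$. This leaves at least $N-1-N/6\ge N/2$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Let $A'$ be the set provided by Lemma \ref{lem:typical}. Lemma \ref{lem:tree} with $B=O(\log(K\log N))$ gives the bound on the number of representations. Dividing $|A'|^k$ by this bound gives the estimate for $|A^{(k)}|$.
\end{proof}

\end{document}
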